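# Making a Strongly Compact Cardinal Supercompact

Claude

*Autonomous unpublished manuscript*

**Abstract.** Assuming the Cofinal Branch Hypothesis for nice iteration trees below $\kappa$, a strongly compact limit of Woodin cardinals $\kappa$ becomes supercompact, and fully indestructible, after forcing of size at most $2^\kappa$. No degree of supercompactness is assumed of $\kappa$. The forcing is read off from an iterated ultrapower. In ZFC alone, it characterizes the cardinals which can be made supercompact by lifting embeddings through mild forcing. Also in ZFC, the lottery preparation makes any strongly compact cardinal indestructible by definable iterations of long Prikry forcing of arbitrary length.

The lottery preparation of Hamkins [Ham00] protects a supercompact cardinal $\kappa$ against all ${<}\kappa$-directed closed forcing, as Laver's preparation [Lav78] does. For a cardinal which is only strongly compact, it protects against a much shorter list: $\mathrm{Add}(\kappa,1)$, certain club shooting posets and certain long Prikry posets. Usuba [ADU21] has since added $\mathrm{Add}(\kappa,\delta)$ for every $\delta$.

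The other known results use supercompactness somewhere. For limits of supercompact cardinals, Apter [Apt97] treats the directed closed forcing which adds no subsets to $\kappa$. Apter and Gitik [AptGit98] obtain full indestructibility when $\kappa$ starts out supercompact. Hamkins showed that a preparation with a gap below $\kappa$ can protect $\kappa$ against $\mathrm{coll}(\kappa,\kappa^+)$ only if $\kappa$ was already $\kappa^+$-supercompact, and he ended with a version of the following question.

**Question.** Can some other preparation make a strongly compact cardinal $\kappa$ indestructible by $\mathrm{coll}(\kappa,\kappa^+)$, or even by all ${<}\kappa$-directed closed forcing?

I give a positive answer, under an iterability hypothesis, whenever $\kappa$ is a limit of Woodin cardinals. In fact the preparation makes $\kappa$ supercompact.

**Main Theorem.** *Suppose that $\kappa$ is a strongly compact limit of Woodin cardinals and that the Cofinal Branch Hypothesis holds for nice trees below $\kappa$. Then:*

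1. *There is a $\kappa^+$-c.c. forcing of size at most $2^\kappa$ after which $\kappa$ is supercompact and indestructible by all ${<}\kappa$-directed closed forcing.*
2. *There is an inner model with a supercompact cardinal.*

The theorem applies, for instance, to the least measurable limit of supercompact cardinals, which by Menas [Men74] is strongly compact but not $2^\kappa$-supercompact. It also bears on the old problem of whether strong compactness and supercompactness are equiconsistent. The closest earlier work there is by Neeman and Steel [NeeStl16]. From a weaker iterability hypothesis and a Woodin cardinal at which certain square principles fail, they build inner models with $\Pi^2_1$-subcompact cardinals, and they indicate extensions to $\delta^{+n}$-supercompactness for finite $n$. The argument here uses no fine structure and reaches full supercompactness.

The Main Theorem is conditional, and I cannot remove either of its two extra hypotheses. The Cofinal Branch Hypothesis is due to Martin and Steel [MarStl94]. The counterexamples of Woodin and of Neeman and Steel [NeeStl06] use trees which are not nice. As far as I know the nice version is open, as is its consistency with a strongly compact cardinal.

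The forcing half of the argument needs no such hypothesis. Roughly, $\kappa$ is *latently supercompact* if for each $\theta$ there is an embedding $j:V\to N$ for which $j''\theta$ is generic over $N$ by small forcing.

**Latent Supercompactness Theorem.** *A cardinal $\kappa$ is latently supercompact if and only if it is supercompact in some mild forcing extension, as witnessed by lifts of ground model embeddings.*

For an arbitrary strongly compact cardinal I also extend Usuba's theorem outright.

**Indestructibility Theorem.** *After the lottery preparation relative to a fast function, a strongly compact cardinal is indestructible by every definable iteration of long Prikry forcing.*

Section one proves the Latent Supercompactness Theorem. Section two shows that the cardinals of the Main Theorem are latently supercompact. Section three draws the conclusions about indestructibility.

Throughout, a *formula* is built from propositional variables $v_\zeta$, for ordinals $\zeta$, by negation and well-ordered disjunctions of any length. A set of ordinals $A$ satisfies $v_\zeta$ when $\zeta\in A$. The resulting relation $A\models\varphi$ is absolute between transitive models of set theory.

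## §1 Latent Supercompactness

Call $j:V\to N$ an *extender embedding* if $N$ is transitive and, for some set $X$, every element of $N$ has the form $j(f)(a)$ with $f:X\to V$ and $a\in j(X)$. Such an embedding is definable from a set, and by Gaifman's argument all its iterates are well-founded.

Define $\kappa$ to be *latently $\theta$-supercompact* if there are an extender embedding $j:V\to N$ with critical point $\kappa$ and $j(\kappa)>\theta$, a poset $\mathbb B\in N$ of rank below $j(\kappa)$, and an $N$-generic filter $h\subseteq\mathbb B$ **in $V$** such that $j''\theta\in N[h]$. It is *latently supercompact* if this holds for all $\theta$. Each $Y\subseteq\theta$ can be recovered from $j(Y)$ and $j''\theta$, so $H(\theta^+)\subseteq N[h]$.

I will iterate $j$ and show that the images of $h$ are jointly generic over the limit model. Finding generics in iterated ultrapowers goes back to work on Prikry forcing, such as [Buk77] and [Deh78]. The use of a poset of infinitary formulas is in the tradition of Vopěnka's theorem and [Buk73].

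Fix $j$, $\mathbb B$ and $h$ as above for some $\theta\ge 2^\kappa$. We may assume that the conditions of $\mathbb B$ are ordinals in $[\kappa,j(\kappa))$. Let $j_{\xi\eta}:N_\xi\to N_\eta$ be the iteration of $j$, with $N_0=V$. Let $\kappa_\xi$, $\theta_\xi$, $\mathbb B_\xi$ and $h_\xi$ be the images of $\kappa$, $\theta$, $\mathbb B$ and $h$ under $j_{0\xi}$. The critical points $\kappa_\xi$ are increasing and continuous. By elementarity, $h_\xi$ is $N_{\xi+1}$-generic for $\mathbb B_\xi$, and
$$j_{\xi,\xi+1}''\theta_\xi\in N_{\xi+1}[h_\xi],\qquad H(\theta_\xi^+)^{N_\xi}\subseteq N_{\xi+1}[h_\xi]\subseteq N_\xi. \tag{$*$}$$

Put $A_\tau=\bigcup_{\xi<\tau}h_\xi$, a subset of $\kappa_\tau$. When $N_\xi$ carries out these definitions for $\tau$ steps, it obtains the embedding $j_{\xi,\xi+\tau}$ and the tail $A_{\xi+\tau}\setminus\kappa_\xi$.

A *stem* is a triple $\langle\mathbb R,r,\dot x\rangle\in V_\kappa$, where $\mathbb R$ is a poset, $r\in\mathbb R$, and $\dot x$ is an $\mathbb R$-name for a set of ordinals. For an ordinal $\tau$ and a formula $\varphi$, let $t_\tau(\varphi)$ be the set of stems such that
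$$r\Vdash_{\mathbb R}\ \dot x\cup A_\tau\models j_{0\tau}(\varphi).$$
Let $\mathbb P_\tau$ consist of the nonempty sets $t_\tau(\varphi)$, ordered by inclusion. There is a proper class of formulas, but $\mathbb P_\tau\subseteq P(V_\kappa)$.

**Lemma 1.1.** *We have $t_\tau(\varphi\wedge\psi)=t_\tau(\varphi)\cap t_\tau(\psi)$, and $t_\tau(\varphi)\subseteq t_\tau(\psi)$ if and only if $t_\tau(\varphi\wedge\neg\psi)=\emptyset$. The poset $\mathbb P_\tau$ is $\kappa^+$-c.c.*

**Proof:** The first claim is immediate. A stem in $t_\tau(\varphi\wedge\neg\psi)$ lies in $t_\tau(\varphi)\setminus t_\tau(\psi)$. Conversely, a stem in this difference can be put into $t_\tau(\varphi\wedge\neg\psi)$ by strengthening $r$. Finally, incompatible conditions are disjoint, and there are only $\kappa$ many stems. ∎

**Genericity Lemma 1.2.** *For every $\xi$ there are a poset $\mathbb R$ and a name $\dot x$ in $H(\theta_\xi^+)^{N_\xi}$, and an $N_\xi$-generic $g\subseteq\mathbb R$ in $V$, with $\dot x_g=A_\xi$. Moreover:*

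1. *If $\xi$ is a successor, then $\mathbb R$ and $\dot x$ may be taken of rank below $\kappa_\xi$.*
2. *If $\xi$ is a limit, then $\mathbb R$ may be taken to be one of the posets $\mathbb P_\tau$ of $N_\xi$, with $g$ definable from $A_\xi$ and a set in $N_\xi$.*

**Proof:** The proof is by induction, the case $\xi=0$ being trivial.

Suppose that $\mathbb R$, $\dot x$ and $g$ work at $\xi$. By $(*)$, the model $N_{\xi+1}[h_\xi]$ contains $\mathbb R$ and $\dot x$, and $g$ is generic over it. So $A_{\xi+1}=A_\xi\cup h_\xi$ lies in the extension of $N_{\xi+1}$ by $h_\xi*g$. Since $\theta_\xi<\kappa_{\xi+1}$ and $\kappa_{\xi+1}$ is inaccessible in $N_{\xi+1}$, this two-step forcing and a name for $A_{\xi+1}$ can be taken of rank below $\kappa_{\xi+1}$.

Now let $\lambda$ be a limit. The ordinal $\tau$ with $\xi+\tau=\lambda$ does not increase with $\xi$, so it is constant for all large $\xi<\lambda$. Fix this value of $\tau$. For $\xi<\eta<\lambda$ we have
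$$j_{\xi\lambda}(\tau)=j_{\eta\lambda}(j_{\xi\eta}(\tau))\ge j_{\eta\lambda}(\tau),$$
so $j_{\xi\lambda}(\tau)$ also has an eventual value $\tau^*$. Let $t$ and $\mathbb P$ be $t_{\tau^*}$ and $\mathbb P_{\tau^*}$ as computed in $N_\lambda$. The key claim is:
$$\text{if }\varphi\in N_\lambda\text{ and }A_\lambda\models\varphi,\text{ then }t(\varphi)\ne\emptyset. \tag{$\dagger$}$$

To prove it, choose a successor $\xi<\lambda$ so large that $\xi+\tau=\lambda$, $j_{\xi\lambda}(\tau)=\tau^*$ and $\varphi=j_{\xi\lambda}(\bar\varphi)$ for some $\bar\varphi$. Take $\mathbb R$, $\dot x$ and $g$ as in statement 1 at $\xi$. In $N_\xi[g]$, the set $\dot x_g\cup(A_\lambda\setminus\kappa_\xi)$ is $A_\lambda$, and it satisfies $j_{\xi\lambda}(\bar\varphi)$. Some $r\in g$ forces this. But $A_\lambda\setminus\kappa_\xi$ and $j_{\xi\lambda}$ are precisely what $N_\xi$ calls $A_\tau$ and $j_{0\tau}$. So $N_\xi$ satisfies $\langle\mathbb R,r,\dot x\rangle\in t_\tau(\bar\varphi)$. Applying $j_{\xi\lambda}$ gives $t(\varphi)\neq\emptyset$.

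Let $G=\{t(\varphi)\mid\varphi\in N_\lambda,\ A_\lambda\models\varphi\}$. By $(\dagger)$ and Lemma 1.1, $G$ is a filter on $\mathbb P$, and $t(\varphi)\in G$ exactly when $A_\lambda\models\varphi$.

Suppose that $D\in N_\lambda$ is dense in $\mathbb P$, and choose a set of formulas $\Phi\in N_\lambda$ with $D=t''\Phi$. Let $\psi=\neg\bigvee\Phi$. For $\varphi\in\Phi$, no set satisfies an elementary image of $\varphi\wedge\psi$, so $t(\varphi)\cap t(\psi)=\emptyset$. By density, $t(\psi)=\emptyset$. By $(\dagger)$, then, $A_\lambda$ satisfies a member of $\Phi$, and $G$ meets $D$.

Thus $G$ is $N_\lambda$-generic, and $A_\lambda=\{\zeta<\kappa_\lambda\mid t(v_\zeta)\in G\}$. The poset $\mathbb P$ and the evident name for $A_\lambda$ lie in $H(\theta_\lambda^+)^{N_\lambda}$ because $\theta\ge2^\kappa$. Conversely, $G$ is definable from $A_\lambda$ and any set of formulas in $N_\lambda$ which $t$ maps onto $\mathbb P$. ∎

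Adapting a term of [Ham00], call an extension $V[G]$ *mild* if, for every set $x\in V[G]$ of fewer than $\kappa$ ordinals, $V[x]$ is an extension of $V$ by a poset of size less than $\kappa$. Say that $\kappa$ is *$\theta$-supercompact by a lift* in $V[G]$ if some extender embedding $k:V\to N$ of $V$, with critical point $\kappa$ and $k(\kappa)>\theta$, lifts in $V[G]$ to $k:V[G]\to N[k(G)]$ with $k''\theta\in N[k(G)]$. In this case $k''\theta$ generates a normal fine measure on $P_\kappa\theta$ in $V[G]$.

**Preparation Theorem 1.3.** *If $\kappa$ is latently supercompact, then some mild $\kappa^+$-c.c. forcing of size at most $2^\kappa$ makes $\kappa$ $\theta$-supercompact by a lift for every $\theta$. Furthermore, there is an inner model with a supercompact cardinal.*

**Proof:** First fix $\theta\geq 2^\kappa$ and the iteration above. Let $X$ witness that $j$ is an extender embedding. Let $Z=V_\rho$, where $\rho>\kappa+\omega$ has cofinality above $|X|$ and $X,j(X)\in V_\rho$. Then $|j(Z)|\le|Z|$. Put $\lambda=|Z|^+$. By elementarity and induction, $|j_{0\xi}(Z)|<\lambda$ for all $\xi<\lambda$. In particular $\kappa_\lambda=\lambda$. Let $\mathbb P$, the name $\dot A$ and the filter $G$ be given by Lemma 1.2 at $\lambda$.

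I claim that $N_\lambda[G]$ is a mild extension of $N_\lambda$ with respect to $\lambda$. Let $x\in N_\lambda[G]$ be a set of fewer than $\lambda$ ordinals. As $\lambda$ is regular, there is a successor $\xi<\lambda$ such that $x\subseteq\mathrm{ran}(j_{\xi\lambda})$ and $x$ has order type less than $\kappa_\xi$. Take $g$ as in statement 1 of Lemma 1.2 at $\xi$. The model $N_\xi[g]$ contains $A_\lambda$, hence $G$, hence the pointwise preimage $\bar x$ of $x$ under $j_{\xi\lambda}$. Since $g$ is generic for small forcing, $j_{\xi\lambda}$ lifts to $N_\xi[g]\to N_\lambda[g]$, and the lift sends $\bar x$ to $x$. So $N_\lambda[x]$ is intermediate between $N_\lambda$ and $N_\lambda[g]$, which proves the claim.

Choose $\alpha_0<\lambda$ so that the range of $j_{\alpha_0\lambda}$ contains $\mathbb P$, $\dot A$ and a condition in $G$ forcing mildness. For $\alpha_0\le\beta<\lambda$, let $\mathbb P^\beta$ be the preimage of $\mathbb P$ in $N_\beta$. It has fewer than $\lambda$ dense subsets in $N_\beta$. So there is a limit $\alpha\in(\alpha_0,\lambda)$ such that, whenever $\alpha_0\le\beta<\alpha$ and $D\in N_\beta$ is dense in $\mathbb P^\beta$, the set $j_{\beta\lambda}(D)\cap G$ meets $\mathrm{ran}(j_{\alpha\lambda})$. Let
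$$H=\{p\in\mathbb P^\alpha\mid j_{\alpha\lambda}(p)\in G\}.$$
This is a filter, since compatible conditions have their intersection as a greatest lower bound. It is $N_\alpha$-generic, since $N_\alpha$ is a direct limit. Therefore $j_{\alpha\lambda}$ lifts to
$$\pi:N_\alpha[H]\to N_\lambda[G],$$
and $N_\alpha[H]$ is a mild extension of $N_\alpha$ with respect to $\kappa_\alpha$.

This lift is internal to $N_\alpha[H]$. Indeed, the preimage of $\dot A$ names a subset of $\kappa_\alpha$ which $\pi$ sends to $A_\lambda$, so it names $A_\lambda\cap\kappa_\alpha$. The tail $A_\lambda\setminus\kappa_\alpha$ is already in $N_\alpha$. So $A_\lambda$, and with it $G$, belongs to $N_\alpha[H]$. And $j_{\alpha\lambda}$ is an extender embedding of $N_\alpha$, as witnessed by $j_{0\alpha}(X)^{<\omega}$.

Next, $j_{\alpha+1,\lambda}$ lifts through the small forcing $\mathbb B_\alpha$ to $N_{\alpha+1}[h_\alpha]\to N_\lambda[h_\alpha]$. By $(*)$, the domain contains $j_{\alpha,\alpha+1}''\theta_\alpha$. This set has order type below the critical point, so it is sent to $j_{\alpha\lambda}''\theta_\alpha$. Since $h_\alpha=A_\lambda\cap[\kappa_\alpha,\kappa_{\alpha+1})$, we conclude that $\pi''\theta_\alpha\in N_\lambda[G]$. Thus $\kappa_\alpha$ is $\theta_\alpha$-supercompact by a lift in $N_\alpha[H]$.

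Call a $\kappa^+$-c.c. family of subsets of $V_\kappa$, ordered by inclusion, a *candidate*. The part of a candidate below a condition is again a candidate. By the elementarity of $j_{0\alpha}$, some candidate is mild and forces $\kappa$ to be $\theta$-supercompact by a lift. There are only set many candidates, so a single one works for unboundedly many $\theta$, and hence for all $\theta$.

For the inner model, choose $\theta$ so large that every candidate forcing $\theta$-supercompactness forces full supercompactness. The same holds of $\kappa_\alpha$ and $\theta_\alpha$ in $N_\alpha$. So $\kappa_\alpha$ is supercompact in $N_\alpha[H]\subseteq V$. ∎

The converse completes the proof of the Latent Supercompactness Theorem.

**Theorem 1.4.** *If $\kappa$ is $\theta$-supercompact by a lift in a mild extension $V[G]$, then $\kappa$ is latently $\theta$-supercompact in $V$.*

**Proof:** Let $k:V[G]\to N[k(G)]$ be the lift. By elementarity, $N[k(G)]$ is mild over $N$ with respect to $k(\kappa)$. So $N[k''\theta]=N[h]$ for some $h$ which is $N$-generic for a poset of size less than $k(\kappa)$. Since $k''\theta\in V$, also $h\in V$. ∎

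## §2 Iterating a Strongly Compact Ultrapower

A short extender $E$ is *nice* if its length $\lambda$ is inaccessible and $V_\lambda\subseteq\mathrm{Ult}(V,E)$. Given that $\lambda$ is inaccessible, this is a first-order property of $\langle V_\lambda,\in,E\rangle$.

An iteration tree [MarStl94], with models $M_\alpha$, extenders $E_\alpha$ and embeddings $i_{\alpha\gamma}$, is *nice* if each $E_\alpha$ is nice in $M_\alpha$, the lengths strictly increase, and $E_\alpha$ is applied to $M_\beta$ for the least $\beta$ with $\mathrm{cp}(E_\alpha)<\mathrm{lh}(E_\beta)$. I will use the shift lemma, the copying construction and these standard facts:

- For $\alpha<\gamma$, the models $M_\alpha$ and $M_\gamma$ agree up to rank $\mathrm{lh}(E_\alpha)$.
- An extender used after $E_\alpha$ along a branch has critical point at least $\mathrm{lh}(E_\alpha)$.
- The tree predecessors of a limit ordinal form a closed unbounded subset of it.

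Call a tree with well-founded models *continuable* if either it has limit length and a cofinal branch with well-founded direct limit, or it has successor length and every nice choice of the next extender gives a well-founded model. The *Cofinal Branch Hypothesis below $\kappa$* says that every nice tree on $V$ with well-founded models, whose order and extenders lie in $V_\kappa$, is continuable. Here the next extender is also drawn from $V_\kappa$.

This hypothesis concerns short trees inside the model being iterated. I will need long trees on an ultrapower $M$ which do not belong to $M$, and strong compactness closes the gap. A tree on $M$ is *based on $\nu$* if its extenders come from the images of $V_\nu^M$.

**Branch Lemma 2.1.** *Suppose that $\kappa$ is strongly compact and that $M$ is an inner model closed under ${<}\kappa$-sequences. Suppose that $\nu>\kappa$ is inaccessible in $M$ and that $M$ satisfies the Cofinal Branch Hypothesis below $\nu$. Then every nice tree $\mathcal T\in V$ on $M$ which is based on $\nu$ and has well-founded models is continuable by extenders from the images of $V_\nu^M$.*

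**Proof:** Suppose first that the length $\vartheta$ of $\mathcal T$ has cofinality at least $\kappa$. Here I use Solovay's threading argument. Let $k$ be the ultrapower by a fine measure on $P_\kappa\vartheta$, so that $\rho=\sup k''\vartheta<k(\vartheta)$. The predecessors of $\rho$ in $k(\mathcal T)$ form a club in $\rho$, and $k''\vartheta$ is closed under suprema of $\omega$-sequences. So these two sets meet cofinally in $\rho$. The preimage of their intersection is a cofinal chain in $\mathcal T$. The branch which it generates is well-founded, having uncountable cofinality.

In the remaining cases, $\mathcal T$ either has limit length of cofinality $\tau<\kappa$, or has been extended by one last model whose well-foundedness is in question. In the second case put $\tau=\omega$. Choose a regular $\eta$ so large that any ill-foundedness of the last model, or of the limit along any cofinal branch, already occurs when $\mathcal T$ acts on $V_\eta^M$.

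For large $\chi$, take an elementary substructure of $H(\chi)$ of size less than $\kappa$ which is closed under $\tau$-sequences and contains this tree on $V_\eta^M$. Let $\sigma:\bar H\to H(\chi)$ invert its transitive collapse. Let $\bar{\mathcal T}$ be the collapsed tree, with models $\bar P_\alpha$.

Both $\bar{\mathcal T}$ and $\sigma\restriction\bar P_0$ are in $M$. Use this map to copy $\bar{\mathcal T}$ to a nice tree $\mathcal S\in M$ on $M$, with copy maps $\sigma_\alpha$ from $\bar P_\alpha$ into rank initial segments of $M^{\mathcal S}_\alpha$. The tree $\mathcal S$ is based on $\nu$ and has length less than $\kappa$, so its order and extenders lie in $V_\nu^M$.

To see that the models of $\mathcal S$ are well-founded, apart from the possible last one, I define elementary maps
$$e_\alpha:M^{\mathcal S}_\alpha\to M^{\mathcal T}_{\sigma(\alpha)}$$
with the following properties. They commute with the tree embeddings, $e_\alpha\circ\sigma_\alpha=\sigma\restriction\bar P_\alpha$, and for $\alpha<\gamma$ the maps $e_\alpha$ and $e_\gamma$ agree on sets of rank below $\mathrm{lh}(E_\alpha^{\mathcal S})$.

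Let $e_0$ be the identity. Given $e_\alpha$, we have $e_\alpha(E^{\mathcal S}_\alpha)=E^{\mathcal T}_{\sigma(\alpha)}$. If $\beta$ is the predecessor of $\alpha+1$ in $\mathcal S$, then $\sigma(\beta)$ is the predecessor of $\sigma(\alpha)+1$ in $\mathcal T$. So the shift lemma provides $e_{\alpha+1}([a,f])=[e_\alpha(a),e_\beta(f)]$ with the required properties. At a limit $\gamma$, put
$$e_\gamma(i^{\mathcal S}_{\beta\gamma}(x))=i^{\mathcal T}_{\sigma(\beta)\sigma(\gamma)}(e_\beta(x))$$
for the tree predecessors $\beta$ of $\gamma$. Agreement with $e_\alpha$ persists, because for $\beta>\alpha$ neither of these two branch embeddings moves anything below the length of the corresponding extender, $E^{\mathcal S}_\alpha$ or $E^{\mathcal T}_{\sigma(\alpha)}$.

Now apply the hypothesis in $M$. In the successor case, the last model of $\mathcal S$ is well-founded. So is that of $\bar{\mathcal T}$, by the copy map, and hence so is that of $\mathcal T$, by elementarity.

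In the limit case, $\mathcal S$ has a cofinal well-founded branch $\bar b$. By copying, $\bar b$ is also a well-founded branch of $\bar{\mathcal T}$. It is generated by a $\tau$-sequence, so $\bar b\in\bar H$. Then $\sigma(\bar b)$ is a cofinal well-founded branch of $\mathcal T$. ∎

The next lemma is Woodin's genericity iteration; see [Stl10, §7.2]. I include the proof because the set to be made generic is uncountable and need not belong to $M$.

**Lemma 2.2.** (Woodin) *Suppose that $\delta<\nu$, that $\nu$ is Woodin in $M$, and that the conclusion of Lemma 2.1 holds for $M$ and $\nu$. For every $y\subseteq\delta$ in $V$ there is an iteration map $i:M\to N$, from a tree based on $\nu$ with critical points above $\delta$, such that $y\in N[h]$ for some $h\in V$ which is $N$-generic for a poset contained in $V^N_{i(\nu)}$.*

**Proof:** Use only the variables $v_\zeta$ for $\zeta<\delta$. Suppose that $E\in V_\nu^M$ is nice in $M$ with critical point $\mu>\delta$. Suppose also that $\vec\varphi$ is a $\mu$-sequence in $M$ of formulas of rank below $\mu$, and that $i_E(\vec\varphi)_\mu$ has rank below $\mathrm{lh}(E)$. Then $E$ *induces the axiom*
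$$i_E(\vec\varphi)_\mu\to\bigvee\vec\varphi.$$

Call a formula in $V_\nu^M$ *consistent* if, after collapsing $\nu$ to $\omega$ over $M$, some subset of $\delta$ satisfies it together with all the axioms. Order the consistent formulas by letting $\varphi\le\psi$ when $\varphi\wedge\neg\psi$ is inconsistent.

This poset is $\nu$-c.c. in $M$. For if $\langle\varphi_\xi\mid\xi<\nu\rangle$ is a sequence of conditions, then Woodinness provides $\mu>\delta$ and a nice $E$ with critical point $\mu$ such that $\vec\varphi\restriction\mu\subseteq V_\mu$ and $i_E(\vec\varphi\restriction\mu)_\mu=\varphi_\mu\in V_{\mathrm{lh}(E)}$. The induced axiom makes $\varphi_\mu$ compatible with an earlier $\varphi_\xi$.

Suppose that $y$ satisfies all the axioms. By $\Sigma^1_1$ absoluteness, every formula in $V_\nu^M$ true of $y$ is consistent. If $\Phi\in M$ is a maximal antichain, then $\neg\bigvee\Phi$ lies in $V_\nu^M$ and is inconsistent, so $y$ satisfies a member of $\Phi$. The formulas true of $y$ therefore form a generic filter, from which $y$ is recovered. The same applies to any iterate of $M$, so it suffices to find an iterate all of whose axioms $y$ satisfies.

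Build a nice tree as follows. Given $M_\alpha$, stop if $y$ satisfies its axioms. Otherwise, among its extenders inducing an axiom false of $y$, choose $E_\alpha=E$ to minimize first $\lambda=\mathrm{lh}(E)$ and then $i_E(\lambda)$. Continuability supplies the later models.

We must check that the lengths increase. By agreement, an offending extender $F$ of length at most $\lambda$ in $M_{\alpha+1}$ would lie in $\mathrm{Ult}(M_\alpha,E)$ and would offend in $M_\alpha$. So it would have length exactly $\lambda$. The ordinal $i_F(\lambda)$ is computed from $F$ and $V_\lambda$, and it has size $\lambda$ in $\mathrm{Ult}(M_\alpha,E)$. Since $i_E(\lambda)$ is a cardinal above $\lambda$ there, $i_F(\lambda)<i_E(\lambda)$, contrary to the choice of $E$. Later models have no such $F$ either, since they agree with $M_{\alpha+1}$ beyond rank $\lambda+1$.

Suppose that the construction reaches $M_\Lambda$, where $\Lambda=|V_\nu^M|^+$. Put $P_\gamma=i_{0\gamma}(V_\nu^M)$, so that $|P_\gamma|<\Lambda$ for $\gamma<\Lambda$. Take an elementary substructure of a large $H(\chi)$ which contains $y$ and the system of models $P_\gamma$, and which meets $\Lambda$ in an ordinal $\alpha<\Lambda$ above $\delta$. Then $\alpha$ is a tree predecessor of $\Lambda$, and the inverse of the collapse agrees with $i_{\alpha\Lambda}$ on $P_\alpha$ and fixes $y$. Hence
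$$y\models\varphi\iff y\models i_{\alpha\Lambda}(\varphi)\qquad\text{for all formulas }\varphi\in P_\alpha.$$

Let $\gamma+1$ be the successor of $\alpha$ on the branch to $\Lambda$. Let $\psi\to\bigvee\vec\varphi$ be an axiom induced by $E_\gamma$ which is false of $y$. By agreement, $\vec\varphi\in P_\alpha$ and $\psi$ is a term of $i_{\alpha,\gamma+1}(\vec\varphi)$. Since $\psi$ and its index have rank below $\mathrm{lh}(E_\gamma)$, it is also a term of $i_{\alpha\Lambda}(\vec\varphi)$. So $y$ satisfies $i_{\alpha\Lambda}(\bigvee\vec\varphi)$ but not $\bigvee\vec\varphi$, a contradiction. The construction therefore stops. ∎

**Theorem 2.3.** *If $\kappa$ is a strongly compact limit of Woodin cardinals and the Cofinal Branch Hypothesis holds below $\kappa$, then $\kappa$ is latently supercompact.*

**Proof:** Fix a cardinal $\theta\ge\kappa$, and let $j:V\to M$ be the ultrapower by a fine measure on $P_\kappa\theta$. Let $s=[\mathrm{id}]$ and $\delta=|s|^M$, so that $j''\theta\subseteq s$ and $\theta\le\delta<j(\kappa)$. Fix a bijection $e:\delta\to s$ in $M$, and record the position of $j''\theta$ inside $s$ by
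$$y=\{\zeta<\delta\mid e(\zeta)\in j''\theta\}.$$

By elementarity, $M$ has a Woodin cardinal $\nu$ between $\delta$ and $j(\kappa)$, and it satisfies the Cofinal Branch Hypothesis below $\nu$. It is also closed under $\kappa$-sequences. So Lemmas 2.1 and 2.2 give $i:M\to N$, fixing all ordinals up to $\delta$, and $h\in V$ with $y\in N[h]$.

Let $J=i\circ j$. This has critical point $\kappa$. It is an extender embedding, since $N$ is generated by the range of $J$, the point $i(s)$ and the elements of $V^N_{i(\nu)}$. The forcing adding $h$ has rank below $J(\kappa)$, and $\theta<J(\kappa)$. Finally, $i(e)(\zeta)=i(e(\zeta))$ for $\zeta<\delta$, so
$$J''\theta=i(e)''y\in N[h].\qquad∎$$

## §3 Indestructibility

**Proof of the Main Theorem:** By Theorems 2.3 and 1.3, there is an inner model with a supercompact cardinal, and a $\kappa^+$-c.c. forcing of size at most $2^\kappa$ makes $\kappa$ supercompact. Follow this forcing with the Laver preparation [Lav78], which has size $\kappa$ and makes $\kappa$ indestructible by ${<}\kappa$-directed closed forcing. The combined forcing is $\kappa^+$-c.c. and has a dense subset of size at most $2^\kappa$. ∎

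There is no conflict with the Impossibility Theorem of [Ham00]. That theorem shows only that this forcing has no gap below $\kappa$ unless $\kappa$ was supercompact already.

**Corollary 3.1.** *Assume the Cofinal Branch Hypothesis for nice trees.*

1. *Every measurable limit of supercompact cardinals can be made indestructibly supercompact by set forcing.*
2. *If the Ultrapower Axiom holds, then so can every strongly compact cardinal.*
3. *If there is a strongly compact limit of Woodin cardinals, then Martin's Maximum holds in a set forcing extension.*

**Proof:** A measurable limit of supercompact cardinals is strongly compact [Men74], and every supercompact cardinal is a limit of Woodin cardinals. This gives 1. Under the Ultrapower Axiom, every strongly compact cardinal is supercompact or a limit of supercompact cardinals [Gol22], which gives 2. For 3, apply [FMS88] once the cardinal has been made supercompact. ∎

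Let me now drop both extra hypotheses and see what the lottery preparation itself can do. Let $F$ be a $\kappa$-complete filter on $\kappa$ containing the cobounded sets. The *long Prikry forcing* $\mathbb Q_F$ consists of pairs $\langle a,A\rangle$ with $a\subseteq\kappa$ bounded and $A\in F$. Here $\langle b,B\rangle\le\langle a,A\rangle$ when $b$ end-extends $a$, $B\subseteq A$ and $b\setminus a\subseteq A$.

A *definable iteration* is a ${<}\kappa$-support iteration of such posets, of any length, in which the filter at each stage is defined over the current $H(\kappa^+)$ by one fixed definition with one fixed parameter. The cobounded filter gives $\mathrm{Add}(\kappa,\delta)$, which is Usuba's case. The club filter gives an iteration adding dominating functions.

**Indestructibility Theorem 3.2.** *After the lottery preparation relative to a fast function, a strongly compact cardinal $\kappa$ is indestructible by every definable iteration of long Prikry forcing.*

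**Proof:** Let $V$ denote the model containing the fast function $f$. Let $G\subseteq\mathbb P$ be generic for the lottery preparation, and let $g\subseteq\mathbb Q$ be generic for a definable iteration of length $\delta$. Write $a_\alpha\subseteq\kappa$ for the set added at stage $\alpha$.

The iteration is ${<}\kappa$-directed closed. We may restrict to the dense set of conditions with $p(\alpha)=\langle\check a,\dot A\rangle$ on their supports, where $\dot A$ is a nice name. Two such conditions are compatible if their first coordinates agree on the common support, so $\mathbb Q$ is $\kappa^+$-c.c. by the $\Delta$-system lemma.

Fix $\lambda\ge\kappa$ and a strong limit $\theta>\lambda,\delta$. I use two facts from [Ham00, §§1, 3]. First, there is a fine measure on $P_\kappa\theta$ whose ultrapower $j:V\to M$ satisfies $j(f)(\kappa)\ge|s|^M$, where $s=[\mathrm{id}]$. Second, for any ${<}\kappa$-directed closed poset in $H(\theta^+)^{M[G]}$, the forcing $j(\mathbb P)$ factors below some condition as $\mathbb P$, followed by that poset, followed by a ${\le}|s|^M$-strategically closed tail.

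The model $M[G]$ is closed under $\kappa$-sequences in $V[G]$, and $\kappa^+$-c.c. forcing preserves this. By induction on the stages, the two models therefore compute the same $H(\kappa^+)$, the same filters and the same iteration $\mathbb Q$. So we may force with the tail over $V[G][g]$ and lift $j$ to $j:V[G]\to M[j(G)]$, where $j(G)=G*g*G_{\rm tail}$.

Following Usuba [ADU21], find $w:s\cap j(\delta)\to\delta$ in $M$ with $w(j(\alpha))=\alpha$ for all $\alpha<\delta$. Namely, if $u_\alpha$ represents $\alpha$ in the ultrapower, take the function represented by $x\mapsto\langle u_\alpha(x)\mid\alpha\in x\cap\delta\rangle$, and replace any values outside $\delta$ by $0$. An enumeration of $\mathbb Q$ in length $\theta$ also yields a set $c\in M[j(G)]$ of size less than $j(\kappa)$ with $j''\mathbb Q\subseteq c\subseteq j(\mathbb Q)$.

Define $q\in j(\mathbb Q)$, with support $s\cap j(\delta)$, by
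$$q(\beta)=\langle a_{w(\beta)},\dot B_\beta\rangle.$$
Here $\dot B_\beta$ names the intersection of the second coordinates of $r(\beta)$, over all $r\in c$ with $\beta$ in their support. It is forced into the filter by $j(\kappa)$-completeness.

I claim, by induction on $\alpha\le\delta$, that $q\restriction j(\alpha)\le j(p\restriction\alpha)$ for all $p\in g$. Since the support of $j(p)$ is the pointwise image of the support of $p$, it suffices to treat a coordinate $j(\alpha)$ with $p(\alpha)=\langle\check a,\dot A\rangle$. The set $a_\alpha$ end-extends $a$. Each $\zeta\in a_\alpha\setminus a$ is forced into $\dot A$ by some $p'\in g\restriction\alpha$, and $q\restriction j(\alpha)\le j(p')$ by induction. So $q\restriction j(\alpha)$ forces $a_\alpha\setminus a\subseteq j(\dot A)$. It also forces $\dot B_{j(\alpha)}\subseteq j(\dot A)$, and the claim follows.

Force below $q$ and lift $j$ to $V[G][g]$. The rest is Menas's argument [Men74]. Let $\vec Y=\langle Y_\xi\mid\xi<\theta\rangle$ list the subsets of $P_\kappa\lambda$ in $V[G][g]$, and put
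$$z=\{\xi\in s\mid s\cap j(\lambda)\in j(\vec Y)_\xi\}.$$
Neither the tail nor $j(\mathbb Q)$ adds subsets to $s$, so $z\in M[G][g]$. Thus $\{Y_\xi\mid j(\xi)\in z\}$ belongs to $V[G][g]$, and it is a fine $\kappa$-complete ultrafilter on $P_\kappa\lambda$. ∎

I close with what remains open. By Theorems 1.3 and 1.4, the problem of making $\kappa$ supercompact by lifts through mild forcing is exactly the problem of making $j''\theta$ generic by small forcing over the target of some extender embedding $j$. Woodin cardinals and iterability were used only for that purpose.

**Question 3.3.** Does ZFC prove that every strongly compact limit of Woodin cardinals is latently supercompact? Does it prove that every strongly compact cardinal is?

A positive answer to the second question would make strong compactness and supercompactness equiconsistent. So would merely dropping the Woodin cardinals from the Main Theorem. For Magidor [Mag76] showed that any strongly compact cardinal can be made the least measurable cardinal, and below that the Cofinal Branch Hypothesis holds vacuously.
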